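# Superfluid and Mott phases of one-dimensional bosons in an optical lattice of any depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of bosons with contact repulsion in a one-dimensional periodic potential, in the continuum and in the thermodynamic limit. For every finite repulsion, every bounded lattice and almost every chemical potential, we prove that the gas is either a Mott insulator at integer filling or a superfluid with strictly positive stiffness. No small parameter and no integrability are needed. The superfluid is fragmented: its largest natural occupation is $O(N^{1-\alpha})$ with $\alpha>0$. In the insulator this occupation is bounded. For finite rings we obtain a sharp inequality between stiffness and charge gap, and we show that the fragmentation order parameter never falls below its ideal Mott value $1/N$. The main step is a bound on the number of many-body states at energies of order $1/L$.

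*Keywords:* optical lattice, superfluid density, Mott insulator, fragmentation, correlation inequalities

## 1. Introduction

Ultracold atoms in one-dimensional optical lattices allow the interaction and the lattice depth to be varied independently. The expected phase diagram consists of Mott lobes at integer filling, surrounded by a superfluid without a condensate [1,2]. At strong repulsion the lobes reach into shallow lattices, where the Bose–Hubbard model does not apply. This pinning was predicted by bosonization [3], observed experimentally [4] and mapped by quantum Monte Carlo [5].

Roy, Roy, Gammal, Chakrabarti and Chatterjee [6] studied this regime numerically for three bosons in three wells. Using an order parameter built from the natural occupations, they identified a fragmented *quasi-superfluid* and an incompletely fragmented *quasi-Mott* state. They proposed these as precursors of thermodynamic phases. This raises the question of which phases the same Hamiltonian has for large particle numbers.

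Rigorous answers have been restricted. The homogeneous gas is superfluid by Galilean invariance. The impenetrable gas reduces to free fermions, and without a lattice it is known not to condense [7]. Renormalization controls the Drude weight of spin chains close to the free-fermion point [8], and superfluidity in a random potential has been proved in a mean-field regime [9]. Condensation, or symmetry breaking, is excluded in one dimension under hypotheses on the static density response [10]. We know of no published proof of superfluidity in a lattice at general coupling and depth.

In the present work we prove that, apart from a null set of chemical potentials, **the gas is superfluid everywhere outside the integer Mott lobes**. This holds for every finite repulsion and every lattice depth. We also bound the fragmentation in both phases. A fragmented superfluid therefore exists as a thermodynamic phase, and no third phase occupies an interval of chemical potentials.

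The method uses two copies of the gas in sum and difference variables. This device is due to Ginibre [11] and has been applied to lattice bosons [12,13]. We combine it with an overlap argument of Lieb–Mattis type [14] and with momentum counting of Lieb–Schultz–Mattis type [15]. We apply the resulting positivity to twists in space and in imaginary time. The first controls the finite-size energy, and the second controls the entropy.

Section 2 introduces the system and the method. Section 3 defines the quantities of interest. Section 4 states and proves the results, and Section 5 concludes.

## 2. System and method

We set $\hbar^2/2m$ and the lattice period equal to one. On a ring of integer length $L$, the Hamiltonian is

$$
H=\sum_{j=1}^N\bigl(-\partial_j^2+V(x_j)\bigr)+g\sum_{i<j}\delta(x_i-x_j),\qquad 0<g<\infty. \tag{1}
$$

The potential $V$ is bounded and 1-periodic, for example $V_0\sin^2\pi x$. By adding a constant we assume $V\ge0$.

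We define $H$ by its quadratic form on symmetric $H^1$ functions. Its lowest eigenvalue $E_N$ is simple. The ground state $\Psi$ is nonnegative and invariant under the translation $\tau$ of all particles by one period. In Fock space the interaction is $\frac g2\int\psi^{\dagger2}\psi^2$.

To probe coherence on a length $r$, we use

$$
T_r=\sum_k e^{-r^2k^2}\hat N_k,\qquad 0\le T_r\le\hat N,
$$

where $\hat N_k$ counts particles of momentum $k$. In position space $T_r$ has the positive kernel $(4\pi r^2)^{-1/2}e^{-(x-y)^2/4r^2}$, summed over periodic images. For $J\ge0$ put

$$
\Omega_L=\inf\operatorname{spec}(H-\mu\hat N-JT_r).
$$

The case $J>0$ is needed only for Section 4.5.

### 2.1. Thermodynamic limit

**Lemma 1.** *The limit $p_{J,r}(\mu)=-\lim_{L\to\infty}\Omega_L/L$ exists. The pressure $p=p_{0,r}$ is convex, and $0\le p(\mu)\le C(1+\mu^2)$.*

*Proof.* Let $e_2>0$ be the lowest energy of two particles in a unit interval with Neumann ends and $V=0$. By scaling, their energy in an interval of length $1/m$, $m\in\mathbb N$, is at least $me_2$. Cut the ring into $mL$ such intervals and group the particles in each into disjoint pairs. This gives

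$$
E_N\ge\tfrac12me_2(N-mL).
$$

Take the least $m$ with $me_2/2\ge|\mu|+J+1$. Then $-e_2m^2L/2\le\Omega_L\le0$, and the infimum is attained by a state $\Phi\ge0$ with $N\le e_2m^2L/2$.

For the limit we use a standard localization, as in [16]. Let $w=\lceil\sqrt L\rceil$. Let $\chi$ equal $\sin(\pi x/2w)$ on $[0,w]$, one on $[w,L]$, $\cos(\pi(x-L)/2w)$ on $[L,L+w]$, and zero elsewhere. Since $\sum_m\chi(x+mL)^2=1$, multiplication by $\chi$ maps periodic functions isometrically into $L^2(0,L+w)$.

Apply this map to every particle of $\Phi$. The potential energy is unchanged and the interaction does not increase. The kinetic energy increases by $O(N/w^2)$. The kernel of $T_r$ is multiplied by

$$
\sum_m\chi(x+mL)\chi(y+mL)=1-O\bigl((x-y)^2/w^2\bigr),
$$

so $\langle T_r\rangle$ changes by $O(Nr^2/w^2)$.

Now tile a long ring with copies of this state. Any additional terms of $T_r$ are nonnegative. Hence $\limsup_M\Omega_M/M\le(\Omega_L+O(1))/(L+w)$, and taking $\liminf_L$ proves convergence. Convexity passes to the limit. ∎

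### 2.2. Two replicas

Take two independent copies of the gas, with fields $\psi_1,\psi_2$ and total Hamiltonian $H^{(2)}$. Define Bose fields $a,b$ by

$$
\psi_1=\frac{a+ib}{\sqrt2},\qquad \psi_2=\frac{a-ib}{\sqrt2}.
$$

The interaction energy of a state $\Xi$ becomes

$$
\frac g4\int_0^L\bigl\|(a(x)^2-b(x)^2)\Xi\bigr\|^2dx+g\int_0^L\|a(x)b(x)\Xi\|^2dx. \tag{2}
$$

Both $H^{(2)}$ and the total $T_r$ are invariant under $O(2)$ acting on $(a,b)$. A rotation $R_\theta$ multiplies $\psi_1,\psi_2$ by opposite phases $e^{\pm i\theta}$. The reflection $b\mapsto-b$ exchanges the replicas.

We allow boundary conditions $u(x+L)=Uu(x)$, $U\in O(2)$, on the two-component one-particle functions. There are three cases.

- $U=1$ describes two separate rings.
- $U=R_\theta$ describes two rings with opposite twists.
- $U=\operatorname{diag}(1,-1)$ joins the copies into a single ring of length $2L$. Every other reflection is conjugate to this one and gives an equivalent system.

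Regard $\Xi$ as a function of the particle positions and their labels $a$ or $b$. Write $|\Xi|$ for its pointwise modulus.

**Lemma 2.** *Let $U$ be a signed permutation matrix and $|U|$ its entrywise modulus. If $\Xi$ obeys the boundary condition $U$, then $|\Xi|$ obeys $|U|$. Taking the modulus preserves the norm and particle number, does not increase $\langle H^{(2)}\rangle$, and does not decrease $\langle T_r\rangle$.*

*Proof.* The statement about the boundary condition is immediate. For the kinetic energy use $|\nabla|\Xi||\le|\nabla\Xi|$. For the first term of (2) use $\bigl||u|-|v|\bigr|\le|u-v|$. The second term and the potential energy are unchanged. Finally, $T_r$ has a nonnegative kernel. ∎

For $U=1$, the Beurling–Deny criterion now shows that $e^{-\beta H^{(2)}}$ preserves nonnegative functions in this representation.

We write $A=L^{-1/2}\int\psi$, so that $\hat N_0=A^\dagger A$. The zero modes $A_1,A_2,a_0,b_0$ of the four fields above satisfy

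$$
a_0^{\dagger2}+b_0^{\dagger2}=2A_1^\dagger A_2^\dagger,\qquad
a_0^\dagger b_0^\dagger=\tfrac i2\bigl(A_1^{\dagger2}-A_2^{\dagger2}\bigr). \tag{3}
$$

### 2.3. Doubling the ring

**Lemma 3.** *On every ring,*

$$
\Omega_L\le-Lp_{J,r}(\mu), \tag{4}
$$

$$
H-\mu\hat N-Je^{-\pi^2r^2/3L^2}\,T_r\ \ge\ -Lp_{J,r}(\mu)-\frac{\pi^2\hat N}{3L^2}. \tag{5}
$$

*Proof.* Since $|\operatorname{diag}(1,-1)|=1$, Lemma 2 gives $\Omega_{2L}\ge2\Omega_L$. Iteration proves (4).

For (5), let $\mathcal E(N,L,J)$ be the lowest $N$-particle eigenvalue of $H-JT_r$. Take two copies of any normalized $N$-particle state. Shift all momenta by $q=\pi/2L$ in one copy and by $-q$ in the other. The product obeys the boundary condition $R_{\pm\pi/2}$. The matrix $|R_{\pm\pi/2}|$ is a reflection, so the modulus of the product is a trial state for the ring of length $2L$. We have

$$
(k+q)^2+(k-q)^2=2k^2+2q^2,\qquad
e^{-r^2(k+q)^2}+e^{-r^2(k-q)^2}\ge2e^{-r^2q^2}e^{-r^2k^2}.
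$$

Lemma 2 therefore gives

$$
\tfrac12\mathcal E(2N,2L,J)\le\mathcal E\bigl(N,L,Je^{-\pi^2r^2/4L^2}\bigr)+\frac{\pi^2N}{4L^2}.
$$

Iterate, using $\sum_{j\ge0}4^{-j}=4/3$ and the fact that $\mathcal E$ decreases with $J$:

$$
2^{-n}\Omega_{2^nL}\le\mathcal E\bigl(N,L,Je^{-\pi^2r^2/3L^2}\bigr)-\mu N+\frac{\pi^2N}{3L^2}.
$$

Letting $n\to\infty$ proves (5). ∎

## 3. Quantities of interest

### 3.1. Natural occupations and order parameter

Let $n_1\ge n_2\ge\dots$ be the eigenvalues of $\rho^{(1)}(x,y)=\langle\psi^\dagger(x)\psi(y)\rangle$ in the ground state. The excited fragmentation and the order parameter of [6] are

$$
F=1-\frac{n_1}N,\qquad \Delta=\sum_i\Bigl(\frac{n_i}N\Bigr)^2\le\frac{n_1}N.
$$

An ideal Mott state with one particle per well has $\Delta=1/N$.

### 3.2. Glauber correlation functions

Let $n(x)=\rho^{(1)}(x,x)$, and let $\rho^{(2)}(x,y)$ be the pair density. Then

$$
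g^{(1)}(x,y)=\frac{\rho^{(1)}(x,y)}{\sqrt{n(x)n(y)}},\qquad
g^{(2)}(x,y)=\frac{\rho^{(2)}(x,y)}{n(x)n(y)}.
$$

### 3.3. Superfluid density and charge gap

Let $E_N(\theta)$ be the lowest energy when the wave function acquires a factor $e^{i\theta}$ as one particle circles the ring. It is even, and analytic near $\theta=0$. The superfluid density and the charge gap are

$$
\rho_s=\lim_{\theta\to0}\frac{L\,[E_N(\theta)-E_N]}{\theta^2},\qquad
G_N=E_{N+1}+E_{N-1}-2E_N.
$$

With this normalization $0\le\rho_s\le N/L$, and $\rho_s=N/L$ when $V=0$.

### 3.4. Compressibility

Call $\mu$ *regular* if there are $\nu\ge0$ and $0<\kappa<\infty$ such that

$$
p(\mu+s)\le p(\mu)+\nu s+\tfrac12\kappa s^2\qquad\text{for all }s\in\mathbb R. \tag{6}
$$

Then $\nu=p'(\mu)$ is the filling and $\kappa$ bounds the compressibility. A convex function has a second-order expansion almost everywhere, and $p$ grows at most quadratically. Hence **almost every $\mu$ is regular**.

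At a regular $\mu$, define the rescaled excess energy

$$
X_L=L\bigl(H-\mu\hat N+Lp(\mu)\bigr)+\frac{\pi^2\hat N}{3L}.
$$

Apply (5) with $J=0$ at $\mu+s$, use (6), and optimize $s$ in each number sector. This gives

$$
X_L\ge\frac{(\hat N-\nu L)^2}{2\kappa}. \tag{7}
$$

Let $N_L=N_L(\mu)$ be any minimizer of $E_N-\mu N$. By (4), its ground state has $X_L\le\pi^2N_L/3L$. Thus (7) implies $N_L=\nu L+O(1)$.

## 4. Results

In the following theorem all quantities refer to the ground state with $N=N_L(\mu)$. Constants may depend on $g$, $V$ and $\mu$, but not on $L$ or $r$.

**Theorem 1.** *Fix any $0<g<\infty$ and any bounded 1-periodic $V$. For almost every $\mu$ with positive filling $\nu$, exactly one of the following holds as $L\to\infty$.*

***(M) Mott insulator.*** *The filling is an integer and is constant near $\mu$. For large $L$,*

$$
N=\nu L,\qquad G_N\ge c>0,\qquad\rho_s\le C/L,\qquad1\le N\Delta\le n_1\le C.
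$$

***(S) Fragmented superfluid.*** *The point $\mu$ is regular, $\nu$ is irrational, and*

$$
\liminf_{L\to\infty}\rho_s\ \ge\ \frac{e^{-2\pi^2\kappa\nu}}{27\pi\kappa}>0. \tag{8}
$$

*Moreover, there is $\alpha>0$ such that $n_1\le CN^{1-\alpha}$, $\Delta\le CN^{-\alpha}$, and*

$$
\frac1{Lr}\int_0^Ldx\int_{|y-x|\le r}\rho^{(1)}(x,y)\,dy\le Cr^{-\alpha},\qquad1\le r\le L/2. \tag{9}
$$

The second theorem holds at every size, including the three-well ring of [6].

**Theorem 2.** *For all $N,L\ge1$,*

$$
|g^{(2)}(x,y)-1|\le|g^{(1)}(x,y)|^2,\qquad\Delta\ge1/N. \tag{10}
$$

*If $N/L$ is not an integer, then*

$$
\rho_s\ge\frac{L\,G_N}{2\pi^2}. \tag{11}
$$

*Consequently, $2\pi^2p''(\mu)\limsup_L\rho_s\ge1$ for almost every $\mu$ in case (S).*

The constant in (11) is optimal. For $V=0$ and $g\to\infty$ one has $E_N\to\pi^2N(N^2-1)/3L^2$, which gives equality. In Luttinger-liquid language, the last assertion says that $K=\pi\sqrt{2\rho_sp''}$ is at least one.

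### 4.1. One- and two-body correlations

We first prove (10). The state $(a_0^{\dagger2}+b_0^{\dagger2})^N|0\rangle$ is nonnegative. By (3), it is a product of two constant $N$-particle wave functions. Evolving it in imaginary time and normalizing shows that $\Psi\otimes\Psi$ is nonnegative in the $(a,b)$ representation. Consider

$$
D=\psi_1^\dagger\psi_1-\psi_2^\dagger\psi_2=i(a^\dagger b-b^\dagger a),
$$

$$
S=i(\psi_1^\dagger\psi_2-\psi_2^\dagger\psi_1)=a^\dagger b+b^\dagger a.
$$

In $\Psi\otimes\Psi$, their normally ordered correlations are

$$
\langle:\!D(x)D(y)\!:\rangle=2\bigl[\rho^{(2)}(x,y)-n(x)n(y)\bigr],\qquad
\langle:\!S(x)S(y)\!:\rangle=2\rho^{(1)}(x,y)^2.
$$

Expanded in $a$ and $b$, the second is a sum of four nonnegative terms. The first is a signed sum of the same terms. This proves the first inequality in (10), which is the analogue of a known comparison between spin components [17]. Since $\iint[n(x)n(y)-\rho^{(2)}]=N$, integration gives $\sum_in_i^2\ge N$. This is the second inequality.

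We will also need, for $N=N_L(\mu)\ge1$,

$$
n_1\le(1+\sqrt\mu)^2\langle\hat N_0\rangle. \tag{12}
$$

The kernel $\rho^{(1)}$ is nonnegative and invariant under lattice translations. Its leading normalized orbital $\varphi\in H^1$ can therefore be chosen nonnegative and 1-periodic. Let $\mathcal K=H-\mu\hat N-\Omega_L\ge0$, with $J=0$, and let $A_\varphi=\int\varphi\psi$. Commuting $A_\varphi$ through $\mathcal K$ and using $\mathcal K\Psi=0$ gives

$$
0\le\langle A_\varphi\Psi,\mathcal KA_\varphi\Psi\rangle
=n_1\Bigl(\mu-\int(\varphi'^2+V\varphi^2)\Bigr)
-g\int\varphi(x)\langle\psi(x)A_\varphi\Psi,\psi(x)^2\Psi\rangle\,dx.
$$

The last integral is nonnegative, so $\int\varphi'^2\le\mu$. Periodicity then gives $\|\varphi\|_\infty\le(1+\sqrt\mu)/\sqrt L$. Inserting this in $n_1=\iint\varphi\rho^{(1)}\varphi$ proves (12).

### 4.2. Current-carrying states and the charge gap

**Lemma 4.** *Let $j\in\frac12\mathbb Z$ and $\epsilon>0$. There is a normalized $N$-particle state $w$ with boundary phase $e^{2\pi ij}$ such that*

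$$
\tau w=e^{2\pi ijN/L}w,\qquad\langle H\rangle_w\le E_N+\frac{4\pi^2j^2\rho_s}L+\epsilon.
$$

*Proof.* Let $u$ be the ground state at twist $\theta=2\pi j/k$, with $k$ a large integer. Write $u=e^{i\theta\sum_lx_l/L}\Psi_\theta$ with $\Psi_\theta$ periodic. For small $\theta$ the ground state is simple, so $\Psi_\theta$ is an eigenvector of $\tau$. Its eigenvalue is an $L$th root of unity and is continuous in $\theta$, so it equals one.

Set $w=|u|(u/|u|)^k$, with $w=0$ where $u=0$. This is a Lipschitz function of $u$, and it has the required boundary phase and translation eigenvalue. Also $|w|=|u|$, and

$$
|\nabla w|^2=k^2|\nabla u|^2-(k^2-1)\bigl|\nabla|u|\bigr|^2.
$$

Since $|u|$ is periodic, its energy is at least $E_N$. Hence $\langle H\rangle_w\le E_N+k^2[E_N(\theta)-E_N]$. Now take $k$ large. ∎

**Lemma 5.** *Let $w,w'$ be orthonormal $N$-particle states, both periodic or both antiperiodic. Then*

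$$
\langle H\rangle_w+\langle H\rangle_{w'}\ge E_{N+1}+E_{N-1}.
$$

*Proof.* The left side is the energy of $\Xi=(w\otimes w'-w'\otimes w)/\sqrt2$, which obeys $U=\pm1$. This state is odd under exchange of the replicas, so it contains an odd number of $b$ particles. Its modulus is periodic and has the same property.

By Lemma 2, the left side is therefore at least the lowest eigenvalue of the periodic $H^{(2)}$ in the odd $2N$-particle subspace. Again by Lemma 2, this eigenvalue has a nonnegative eigenvector. That eigenvector overlaps

$$
a_0^\dagger b_0^\dagger\bigl(a_0^{\dagger2}+b_0^{\dagger2}\bigr)^{N-1}|0\rangle,
$$

which is strictly positive on all odd configurations. By (3), the latter state lies in the replica sectors $(N\pm1,N\mp1)$. The eigenvalue thus belongs to one of these sectors, and is at least $E_{N+1}+E_{N-1}$. ∎

To prove (11), take $w$ from Lemma 4 with $j=\frac12$, and put $w'=\bar w$. Their translation eigenvalues $e^{\pm i\pi N/L}$ differ when $N/L\notin\mathbb Z$, so they are orthogonal. Lemma 5 gives $G_N\le2\pi^2\rho_s/L+2\epsilon$, as required.

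For the last assertion of Theorem 2, note that a given $N$ minimizes $E_N-\mu N$ on an interval of $\mu$ of length at most $G_N$. Take regular $\mu_1<\mu_2$ whose fillings lie strictly between the same consecutive integers. Since $N_L(\mu)$ is nondecreasing, (11) gives for large $L$

$$
\int_{\mu_1}^{\mu_2}\frac{d\mu}{\rho_s}\le\frac{2\pi^2}L\bigl[N_L(\mu_2)-N_L(\mu_1)+1\bigr].
$$

The right side tends to $2\pi^2[p'(\mu_2)-p'(\mu_1)]$. Fatou's lemma and Lebesgue differentiation complete the proof of Theorem 2.

### 4.3. Mott plateaus

Suppose that $p$ is affine, with slope $\nu>0$, on $[\mu-\delta,\mu+\delta]$. Applying (5) at the two endpoints gives

$$
E_N-\mu N+Lp(\mu)\ge\delta|N-\nu L|-\frac{\pi^2N}{3L^2}. \tag{13}
$$

At $N=N_L$ the left side is nonpositive by (4). Thus $|N_L-\nu L|=O(1/L)$, and the integers $N_{L+1}-N_L$ converge to $\nu$. So $\nu$ is an integer, and $N_L=\nu L$ for large $L$.

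By (13), $\mathcal K\ge\delta/2$ in the sectors $N_L\pm1$ for large $L$. Hence $G_N\ge\delta$. A double commutator, as in [18], gives

$$
\tfrac\delta2\bigl(2\langle\hat N_0\rangle+1\bigr)\le\bigl\langle[A,[\mathcal K,A^\dagger]]\bigr\rangle=\int_0^1V\,dx-\mu+2g\nu.
$$

Together with (10) and (12), this proves $1\le N\Delta\le n_1\le C$.

For the stiffness we follow Kohn's idea [19]. Lemma 5, applied to the two lowest eigenstates, shows that the gap above $\Psi$ at fixed $N$ is at least $\delta$. Let $\xi=\sum_lx_l/L$. The state $e^{2\pi i\xi}\Psi$ has excess energy $4\pi^2N/L^2$, so the variance of $e^{2\pi i\xi}$ in $\Psi^2$ is $O(1/L)$. For some $\xi_0$, the event $\operatorname{dist}(\xi-\xi_0,\mathbb Z)\ge\frac14$ therefore has probability $O(1/L)$.

Choose a smooth $f$ with $f(\xi+1)=f(\xi)+1$, with $|f'|\le4$, and with $f'$ supported on this event. The trial state $e^{i\theta f(\xi)}\Psi$ gives

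$$
\rho_s\le\frac NL\langle f'(\xi)^2\rangle=O(1/L).
$$

Thus (M) holds in the interior of every plateau of positive filling.

Each rational filling that is not a plateau value occurs for at most one $\mu$, and there are countably many plateau endpoints. Almost every remaining $\mu$ is therefore regular with irrational filling. It remains to prove (S) at all such points.

### 4.4. Many-body entropy and superfluid density

Let $Z_N(\beta)=\operatorname{Tr}_Ne^{-\beta H}$, with $Z_N=0$ for $N<0$. The quantity

$$
z_N=e^{\beta E_N}Z_N(\beta)
$$

is the effective number of states within energy $1/\beta$ of the ground state.

**Lemma 6.** *For all $N$, $L$ and $\beta>0$,*

$$
\sum_{q\in\mathbb Z}(-1)^qZ_{N+q}(\beta)Z_{N-q}(\beta)\le Z_N(2\beta). \tag{14}
$$

*Proof.* Work with $2N$ particles and $U=1$. Write $\Gamma(O)$ for the action of $O\in O(2)$ on all particles. In the replica sector $(N+q,N-q)$, the operator $\Gamma(R_{\pi/2})$ equals $(-1)^q$. So the left side of (14) is $\operatorname{Tr}\Gamma(R_{\pi/2})e^{-\beta H^{(2)}}$.

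In the $(a,b)$ representation, $\Gamma(R_{\pi/2})$ interchanges the two labels and multiplies by a sign. The operator $e^{-\beta H^{(2)}/2}$ has a nonnegative Hilbert–Schmidt kernel $Q$. The trace therefore has the form $\iint\pm Q(\bar\eta,\zeta)Q(\zeta,\eta)$, where $\bar\eta$ is the configuration $\eta$ with its labels interchanged.

Dropping the signs gives the upper bound $\operatorname{Tr}\Gamma(|R_{\pi/2}|)e^{-\beta H^{(2)}}$. The reflection $|R_{\pi/2}|$ is conjugate to the exchange of replicas by a rotation, which commutes with $H^{(2)}$. The trace with that exchange is $Z_N(2\beta)$. ∎

**Lemma 7.** *Let $\mu$ be regular and $\beta=3\kappa L$. Then*

$$
\limsup_{L\to\infty}z_{N_L}\le\tfrac32e^{\pi^2\kappa\nu}. \tag{15}
$$

*Proof.* Fix $L$ and consider

$$
f_N=\ln Z_N(\beta)+\beta(\mu N-Lp)+(N-\nu L)^2.
$$

We first check that $f_N$ has a maximum. Let $H_0$ be the kinetic energy. Then $H\ge\frac34E_N+\frac14H_0$, and

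$$
\operatorname{Tr}_Ne^{-\beta H_0/4}\le\prod_{k\ne0}\bigl(1-e^{-\beta k^2/4}\bigr)^{-1}
$$

uniformly in $N$. By (7), $f_N\le-\frac98N^2+N^2+O(N)$ as $N\to\infty$. So a maximizer $M$ exists.

The inequality $f_{M+q}+f_{M-q}\le2f_M$ means that

$$
Z_{M+q}(\beta)Z_{M-q}(\beta)\le e^{-2q^2}Z_M(\beta)^2.
$$

This is also trivially true for $|q|>M$. Insert it in (14) for odd $q$, and drop the terms with even $q\ne0$. Since $\sum_{q\ \mathrm{odd}}e^{-2q^2}<\frac13$, we obtain

$$
\tfrac23Z_M(\beta)^2\le Z_M(2\beta)\le e^{-\beta E_M}Z_M(\beta).
$$

Thus $z_M\le\frac32$.

To pass from $M$ to $N_L$, write

$$
f_N=\ln z_N-\beta(E_N-\mu N+Lp)+(N-\nu L)^2.
$$

By (4), $\ln z_{N_L}\le f_{N_L}\le f_M$. With $m=M-\nu L$, (7) gives

$$
f_M\le\ln\tfrac32+\pi^2\kappa\Bigl(\nu+\frac mL\Bigr)-\frac{m^2}2
\le\ln\tfrac32+\pi^2\kappa\nu+\frac{\pi^4\kappa^2}{2L^2}.\qquad∎
$$

We can now prove (8). A small stiffness would produce more low-lying current-carrying states than (15) allows.

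Let $\nu$ be irrational and fix $n$. Since $N_L/L\to\nu$, the translation eigenvalues $e^{2\pi ijN_L/L}$, for integers $|j|\le n$, are distinct when $L$ is large. By Lemma 4, the sector with index $j$ contains an eigenvalue at most $E_{N_L}+4\pi^2j^2\rho_s/L$. Therefore

$$
z_{N_L}\ge\sum_{|j|\le n}e^{-12\pi^2\kappa\rho_sj^2}.
$$

Let $\sigma=\liminf_L\rho_s$. Pass to a subsequence realizing $\sigma$, and then let $n\to\infty$. By (15),

$$
\sum_{j\in\mathbb Z}e^{-12\pi^2\kappa\sigma j^2}\le\tfrac32e^{\pi^2\kappa\nu}.
$$

In particular $\sigma>0$. By Poisson summation, the left side is at least $(12\pi\kappa\sigma)^{-1/2}$. Rearranging gives (8).

### 4.5. Fragmentation of the superfluid

The remaining bounds hold at every regular $\mu$ with $\nu>0$. As in [10], the mechanism is the uncertainty between number and phase. Here it causes a fixed loss of coherence each time the ring is doubled.

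By (7),

$$
\frac{\pi^2\hat N}L\le X_L+C_1,\qquad C_1=\pi^2\nu+\tfrac12\pi^4\kappa. \tag{16}
$$

Choose an integer $R$ with $R^2>9\kappa C_1$, and set

$$
\varepsilon=\frac1{32R^2},\qquad\Lambda=\frac{R^2}{18\kappa\varepsilon},\qquad
2^{-\alpha}=\frac{1+C_1/(2\Lambda)}{1+\varepsilon}.
$$

Then $\alpha>0$. Let $B_\ell$ be the least constant such that, on the ring of length $\ell$,

$$
\hat N_0+1\le B_\ell(\Lambda+X_\ell).
$$

It is finite by (16).

**Lemma 8.** $B_{2\ell}\le2^{1-\alpha}B_\ell$.

*Proof.* Let $\Phi$ be a normalized $N$-particle state on the ring of length $2\ell$. View it as a two-replica state with $U=\operatorname{diag}(1,-1)$. The zero mode of the long ring is then $a_0=(A_1+A_2)/\sqrt2$.

The modulus $\Xi=|\Phi|$ lives on two separate rings and has $\|a_0\Xi\|\ge\|a_0\Phi\|$. Put $Y=X_\ell\otimes1+1\otimes X_\ell$. Lemma 2 and (16) give

$$
2\langle Y\rangle_\Xi\le\langle X_{2\ell}\rangle_\Phi+\frac{\pi^2N}{2\ell}\le2\langle X_{2\ell}\rangle_\Phi+C_1. \tag{17}
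$$

For $s\in\mathbb Z$, let $\Xi_s$ be the component with $s$ particles in the first ring. Define

$$
t_s=\langle\Xi_s,(A_1^\dagger A_1+A_2^\dagger A_2+2)\Xi_s\rangle^{1/2},\qquad
Y_s=\langle\Xi_s,Y\Xi_s\rangle,
$$

and put $\mathcal T=\sum_st_s^2$ and $\mathcal D=\sum_s(t_{s+1}-t_s)^2$. By the definition of $B_\ell$,

$$
t_s^2\le B_\ell\bigl(2\Lambda\|\Xi_s\|^2+Y_s\bigr). \tag{18}
$$

Since $A_1^\dagger$ and $A_2$ commute, $|\langle\Xi_{s+1},A_1^\dagger A_2\Xi_s\rangle|$ is bounded by each of

$$
\|A_1\Xi_{s+1}\|\,\|A_2\Xi_s\|\qquad\text{and}\qquad\|A_2^\dagger\Xi_{s+1}\|\,\|A_1^\dagger\Xi_s\|.
$$

By Cauchy–Schwarz, their average is at most $t_st_{s+1}/2$. Hence

$$
\langle\hat N_0+1\rangle_\Phi\le\tfrac12\mathcal T+\tfrac12\sum_st_st_{s+1}=\mathcal T-\tfrac14\mathcal D. \tag{19}
$$

Call $s$ *far* if $|s-\nu\ell|\ge R$. For such $s$, (7) gives $Y_s\ge9\varepsilon\Lambda\|\Xi_s\|^2$. Then (18) and $\varepsilon\le\frac19$ give $3\varepsilon t_s^2\le B_\ell Y_s$.

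At most $2R$ indices are not far. For each of them, $s+2R$ is far and $t_s^2\le2t_{s+2R}^2+4R\mathcal D$. Therefore

$$
\varepsilon\mathcal T\le3\varepsilon\sum_{s\ \mathrm{far}}t_s^2+8\varepsilon R^2\mathcal D
\le B_\ell\langle Y\rangle_\Xi+\tfrac14\mathcal D.
$$

Combining this with (17)–(19),

$$
\begin{aligned}
(1+\varepsilon)\langle\hat N_0+1\rangle_\Phi
&\le\mathcal T-\tfrac14\mathcal D+\varepsilon\mathcal T
\le B_\ell\bigl(2\Lambda+2\langle Y\rangle_\Xi\bigr)\\
&\le2B_\ell\Bigl(1+\frac{C_1}{2\Lambda}\Bigr)\langle\Lambda+X_{2\ell}\rangle_\Phi.\qquad∎
\end{aligned}
$$

Thus $B_\ell\le B_1\ell^{1-\alpha}$ whenever $\ell$ is a power of two. We transfer this bound to all rings through the pressure. Fix such an $\ell$, and take $r=\ell$ and $J=1/(4\ell B_\ell)$.

On the ring of length $\ell$, choose a nonnegative ground state of $H-\mu\hat N-JT_\ell$. Positivity gives $\langle\hat N_k\rangle\le\langle\hat N_0\rangle$ for all $k$, so $\langle T_\ell\rangle\le2\langle\hat N_0\rangle$. By (4) and (16),

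$$
\ell^2(p_{J,\ell}-p)\le\tfrac12\langle\Lambda+X_\ell\rangle-\langle X_\ell\rangle+\tfrac13\langle X_\ell+C_1\rangle\le\Lambda+C_1.
$$

Now let $L\ge\ell$ be arbitrary. Evaluate (5) in the ground state $\Psi$ with $N_L$ particles, and use (4) with $J=0$:

$$
Je^{-\pi^2/3}\langle T_\ell\rangle_\Psi\le L(p_{J,\ell}-p)+\frac{\pi^2N_L}{3L^2}\le\frac{CL}{\ell^2}.
$$

Hence $\langle T_\ell\rangle_\Psi\le CL\ell^{-\alpha}$.

Given $1\le r\le L/2$, choose a power of two with $\ell\le r<2\ell$. The kernel of $T_\ell$ is at least $c/r$ for $|x-y|\le r$, and $\rho^{(1)}\ge0$. This proves (9). Taking $r=L/2$ gives $\langle\hat N_0\rangle\le CL^{1-\alpha}$, and (12) gives the bounds on $n_1$ and $\Delta$. This completes the proof of Theorem 1. ∎

## 5. Conclusion

For every finite contact repulsion and every bounded lattice, the one-dimensional Bose gas is an integer Mott insulator or a superfluid at almost every chemical potential with positive filling. Superfluidity follows from two estimates. Finite compressibility limits the number of states at energies of order $1/L$, while a vanishing stiffness at irrational filling would produce arbitrarily many.

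The theorem also shows how the few-body picture of [6] changes with system size. In both phases $F\to1$ and $\Delta\to0$, so the leading occupation of about 70% found for three atoms does not persist. Inside any Mott lobe, however shallow the lattice, $\Delta$ lies between $1/N$ and $C/N$. Outside the lobes, fragmentation coexists with a positive superfluid density.

The theorem does not decide which integer lobes are open, and so it does not locate the pinning transition. Its exceptional null set includes the lobe edges and the isolated chemical potentials of rational filling, among them that of a closed lobe. The constant in (8) and the exponent $\alpha$ are not optimal. Removing the exceptional set, and identifying the decay exponent with Haldane's value $1/2K$ in the presence of the lattice, are not addressed here.
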